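\documentclass[11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\HH}{\mathbb H}
\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Em}{\mathbf E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cW}{\mathcal W}
\newcommand{\sC}{\mathsf C}
\newcommand{\sJ}{\mathsf J}
\newcommand{\sK}{\mathsf K}
\newcommand{\sN}{\mathsf N}
\newcommand{\sn}{\mathsf n}
\newcommand{\hG}{\widehat G}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\dv}{div}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

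\begin{document}
\title[The spectral gap of the Dirac operator]{The spectral gap of the Dirac operator\\ on typical hyperbolic surfaces of high genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the Dirac spectrum of a Weil--Petersson random closed hyperbolic surface of large genus $g$ at the scale $1/g$ of the eigenvalue spacing. Near zero it converges to one of the two hard-edge processes of the symmetry class DIII, according to the parity of the spin structure. In particular, on a typical surface, the proportion of even spin structures with spectral gap larger than $t/g$ tends to $e^{-t^2/2}$. At every positive energy the limit is the sine process of the Gaussian Symplectic Ensemble.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Setting and motivation}
Let $X$ be a closed hyperbolic surface of genus $g$, sampled with the Weil--Petersson probability measure $\PP_g$, and let $\cA=4\pi(g-1)$ be its area. Each of the $2^{2g}$ spin structures $\varepsilon$ on $X$ carries a Dirac operator $D$. Monk and Stan \cite{MS} proved that, for typical $X$ and all $\varepsilon$, the eigenvalues of $D$ have density $\cA\rho$ on intervals much longer than $(\log g)^{-1/2}$. Here
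\[
\rho(\lambda)=\frac{\lambda\coth(\pi\lambda)}{4\pi},
\]
and the systematic double multiplicity is removed. Since $\rho(0)>0$, the spectral gap is $O((\log g)^{-1/2})$. Consecutive eigenvalues are much closer than this, at distance about $1/g$. How large is the gap really, how are individual eigenvalues distributed, and does their distribution depend on $\varepsilon$? We answer these three questions.

\subsection{The low-lying spectrum}
The \emph{parity} $\nu\in\{0,1\}$ of $\varepsilon$ is $\frac12\dim\ker D$ modulo $2$. It is a topological invariant, and each parity occurs for $2^{g-1}(2^g\pm1)$ spin structures \cite{At}. After removing $2\nu$ zeros, the spectrum of $D$ consists of numbers $\pm\lambda_j$, each taken twice, with $0\le\lambda_1\le\lambda_2\le\cdots$.

The Gaussian ensembles of class DIII \cite{AZ} have positive eigenvalues $x_1<\dots<x_n$ with density proportional to
\begin{equation}\label{DIII}
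\prod_j x_j^{1+4\nu}e^{-x_j^2/(2n)}\prod_{j<k}(x_k^2-x_j^2)^4 .
\end{equation}
As $n\to\infty$ they converge to a \emph{hard-edge process} $(x^\nu_j)_{j\ge1}$; see \cite{RR} or Section~\ref{s:end}.

\begin{theorem}\label{main}
Let $\nu\in\{0,1\}$ and let $f:\RR^m\to\RR$ be bounded and continuous. As $g\to\infty$, the average of $f(g\lambda_1,\dots,g\lambda_m)$ over the spin structures of parity $\nu$ on $X$ converges in $\PP_g$-probability to $\EE f(x_1^\nu,\dots,x_m^\nu)$.
\end{theorem}

Thus the spectrum of a typical surface does feel the spin structure at the scale $1/g$, and the limit depends on its parity. For $\nu=0$, the substitution $x_j^2\mapsto x_j^2+t^2$ in \eqref{DIII} shows that $x_1>t$ has probability exactly $e^{-t^2/2}$. We obtain the law of the gap.

\begin{corollary}
For every $t\ge0$, the proportion of even spin structures on $X$ for which $D$ has no eigenvalue in $[-t/g,t/g]$ converges in probability to $e^{-t^2/2}$.
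\end{corollary}

\subsection{The bulk of the spectrum}
Away from zero the parity disappears, and we obtain the statistics predicted by the Bohigas--Giannoni--Schmit conjecture \cite{BGS}, in the large genus regime. Let $\mathrm{Sine}_4$ be the bulk limit of the Gaussian Symplectic Ensemble (GSE), with intensity $1/\pi$.

\begin{theorem}\label{bulk}
Let $E>0$, $\nu\in\{0,1\}$, and let $f$ be a bounded, vaguely continuous function of a point configuration. The average of $f(\{\pi\cA\rho(E)(\lambda_j-E)\}_j)$ over the spin structures of parity $\nu$ converges in probability to $\EE f(\mathrm{Sine}_4)$.
\end{theorem}

Unlike \cite{MS}, we consider only closed surfaces, and our statements concern averages over spin structures.

\subsection{Earlier work}
For the Laplacian, the typical gap tends to $1/4$ \cite{AM}, at a polynomial rate \cite{HMT}. For the Dirac operator, upper bounds on the gap are proved in \cite{GPSX}, and special surfaces of large genus with a uniform gap are constructed in \cite{AG}. We know of no earlier lower bound for the typical gap. Rudnick \cite{Ru} for the Laplacian, and Marklof and Monk \cite{MM} for the Dirac operator, found the random matrix variance of smooth linear statistics. They let $g\to\infty$ first, so their windows contain a number of eigenvalues of order $g$. Kim and Tao \cite{KT} reach polynomially small windows for the Laplacian on random covers. Theorem~\ref{main} is analogous to the Katz--Sarnak laws for low-lying zeros in families \cite{KS}.

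Our method is to show that Weil--Petersson Brownian motion acts on $D$ like Dyson's Brownian motion \cite{Dy}. We borrow several ideas: local laws along characteristics \cite{vSW,YY}, quantum ergodicity on large surfaces \cite{LS}, and the mixing of eigenvectors under Dyson's flow \cite{BY}. Reducing universality to microscopic loop equations is the idea of Bourgade and Huang \cite{BH}. Their characterisation of the sine process is used for Theorem~\ref{bulk}. It does not cover the hard edge, for which we give a direct argument.

\section{Preliminaries}

We fix $E\ge0$ and $\nu$, and take $g$ large. Implied constants may depend on $E$ and on the fixed parameters $\ell_0,\xi,r$ introduced below. Exponents called $c$ are positive and independent of $\xi$ and $r$.

\subsection{Spin structures and the Dirac operator}
Let $\mathsf G=\mathrm{SL}_2(\RR)$, and put $|b|=d(i,bi)$ for $b\in\mathsf G$. A spin structure on $X=\Gamma\backslash\HH$ is a lift $\Gamma_\varepsilon\subset\mathsf G$ of $\Gamma$. Spinors are pairs $\psi=(\psi_+,\psi_-)$ of functions of weights $\pm1$ on $\Gamma_\varepsilon\backslash\mathsf G$. In the coordinate $\zeta=x+iy$, the raising and lowering operators on weight $k$ are $\partial_+=2iy\partial_\zeta+k/2$ and $\partial_-=-2iy\partial_{\bar\zeta}-k/2$. We set
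\[
D\psi=(i\partial_+\psi_-,\,i\partial_-\psi_+),\qquad \sC\psi=(\psi_+,-\psi_-),\qquad \sJ\psi=\sC\bar\psi .
\]
Then $\sC D=-D\sC$, $\sJ D=D\sJ$, $\sJ^2=-1$ and $\sJ\sC=-\sC\sJ$. Put $A^\tau=\sJ A^*\sJ^{-1}$. Functions of $D$ are fixed by $\tau$, and $\sC^\tau=-\sC$.

Write $U_b\psi(p)=\psi(pb)$. A \emph{convolution operator} is an operator $\int k(b)U_b\,db$; its kernel on $X$ is the Poincar\'e series of $k$. On spinors, we call it \emph{radial} if it is also invariant under the reflections of $\HH$. By Selberg's principle, a radial operator acts by a scalar on local solutions of $D\psi=z\psi$, so it is a function of $D$. Every convolution operator on spinors has the form $\varphi_1(D)+\varphi_2(D)\sC$.

In a parallel frame, the radial solutions of $(D-z)k=0$ on $\HH$ are $a(d)/\cosh\frac d2+b(d)\mathbf n/\sinh\frac d2$. Here $\mathbf n$ is Clifford multiplication by the radial vector, $a'=z\coth(\frac d2)b$ and $b'=-z\tanh(\frac d2)a$; see \cite{Ca}. The resolvent kernel $G_\HH(z)$ is the solution with $a,b$ asymptotic to multiples of $e^{izd}$, normalised by the value of $b(0)$. For real $z$ this value cannot vanish, because $\Im(a\bar b)$ is conserved. So $G_\HH$ is analytic up to the real axis, including $z=0$, and for bounded $z$ with $\Im z\ge0$,
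\begin{equation}\label{decay}
|\nabla^m\partial_z^jG_\HH|\lesssim(1+d)^je^{-(1/2+\Im z)d}\qquad(d\ge1).
\end{equation}
The jump of $G_\HH$ across $E$ is $2\pi i\Phi_E$, where $\Phi_E$ is the regular radial solution. It satisfies $|\Phi_E|\asymp e^{-d/2}$, and its trace on the diagonal is $2\rho(E)$.

For a function or kernel $\psi$, we write $\psi^\sharp$ for its $C^m$ norm on balls of radius $m$ around each variable. The constant $m$ may increase finitely many times. The letter $\sK$ denotes the Poincar\'e series of some nonnegative integrable function of $d$. It is bounded on every $L^q(X)$.

\subsection{Random hyperbolic surfaces}
To prove convergence in probability we use two spin structures. Our sample space is the finite cover of moduli space made of triples $(X,\varepsilon_1,\varepsilon_2)$, with both $\varepsilon_e$ of parity $\nu$. We still write $\PP_g$ for its Weil--Petersson measure. Both spinor spaces $\cH_1,\cH_2$ lie in $L^2(Y)$, where $Y=(\Gamma_{\varepsilon_1}\cap\Gamma_{\varepsilon_2})\backslash\mathsf G$ is given total mass $\cA$. Averages over $Y$ are written $\langle\cdot\rangle$. We omit the index $e$ when it plays no role.

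Fix a small $\ell_0>0$. Let $R_0=\frac1{20}\log g$ and $\Lambda=1/\log\log g$. For a constant $c_0=c_0(\ell_0)$ and a sequence $\theta_g\to0$, call a triple \emph{good} if:
\begin{itemize}
\item[(G1)] the systole of $X$ exceeds $\ell_0$;
\item[(G2)] the double cover defined by $\varepsilon_1-\varepsilon_2$ is connected, with Laplace gap at least $c_0$;
\item[(G3)] for each $x\in\HH$, the $\gamma\in\Gamma$ with $d(x,\gamma x)\le R_0$ generate a cyclic group;
\item[(G4)] the set $\{\inj\le L\}$ has area at most $\Lambda^{-1}e^{(2+\theta_g)L}$ for all $L\le R_0$.
\end{itemize}

\begin{lemma}\label{good}
For suitable $c_0$ and $\theta_g$, there is a compactly supported Lipschitz function $0\le\chi\le1$, positive only on good triples, with $\limsup_g\EE_g[1-\chi+|\nabla\chi|^2]\le C\ell_0$, where $C$ is absolute.
\end{lemma}

\begin{proof}
Call a triple very good if it satisfies (G1)--(G4) with $2c_0,2R_0,\Lambda^{-1/2},\theta_g/2$ in place of $c_0,R_0,\Lambda^{-1},\theta_g$. We first show that (G1) implies this, outside an event of probability $o(1)$.

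By \cite{MT}, with high probability (G3) holds and all primitive closed geodesics shorter than $4R_0$ are simple. A geodesic of length $\ell\le2L$ contributes area $O(\ell e^L/\sinh\frac\ell2)$ to $\{\inj\le L\}$. The expected number of simple geodesics with length in $d\ell$ is $O(\ell e^\ell d\ell)$ \cite{Mi}. The expected area is therefore $O((1+L)^2e^{2L})$. Markov's inequality gives (G4) if $\theta_g\to0$ slowly.

With high probability $X$ itself has a uniform Laplace gap \cite{Mi}. Suppose the double cover has an odd real eigenfunction $\psi$ with small eigenvalue $\lambda$ and mean square $1$. Then $|\psi|-1$ has mean square $O(\lambda)$. Cover $X$ by $O(g)$ discs of radius $\ell_0/10$, with bounded overlap. By the Poincar\'e inequality, for all but $O(\lambda g)$ discs, $\psi$ is close to $1$ in mean square on one sheet over the tripled disc. These sheets match on overlaps. So $\varepsilon_1-\varepsilon_2$ is represented by a \v Cech cocycle with $O(\lambda g)$ nontrivial values. For $\lambda\le2c_0$ small, there are at most $2^g$ such classes. This gives (G2).

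Where the systole exceeds $\ell_0/2$, harmonic Beltrami differentials satisfy $\|\mu\|_\infty\lesssim\|\mu\|_2$. Hence Weil--Petersson distance controls bi-Lipschitz distance, and triples with systole above $\ell_0$ within distance $c\theta_g$ of a very good triple are good. Let $\chi=\chi_1\chi_2$. Here $\chi_2$ decreases linearly with this distance, and $\chi_1$ increases from $0$ to $1$ as the systole goes from $2\ell_0$ to $3\ell_0$. The systole is below $3\ell_0$ with probability at most $C\ell_0^2$ \cite{Mi}, and short lengths satisfy $|\nabla\ell|^2\le C\ell$ \cite{Wo2}. The claim follows if $\theta_g\to0$ slowly enough.
\end{proof}

On a good triple, $\#\{\gamma:d(x,\gamma y)\le L\}$ is $O(1+L)$ for $L\le R_0/2$, and always $O(e^L)$. By (G2), a fixed tensor power of the representation of $\mathsf G$ on functions of mean zero in $L^2(Y)$ is tempered \cite{CHH}. By spectral transfer \cite{Ne}, a kernel bounded by $e^{-L}$ and supported in $L\le|b|\le L+1$ has norm $O(e^{-cL})$ on this space. Interpolating and summing over $L$, we get, for $1<q<\infty$ and uniformly in compactly supported $k$,
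\begin{equation}\label{gap}
|k(b)|\le(1+|b|)^Ce^{-|b|}\quad\Longrightarrow\quad \Big\|\int k(b)U_b(f-\langle f\rangle)\,db\Big\|_q\lesssim\|f\|_q .
\end{equation}

\subsection{Deformations}
Harmonic Beltrami differentials are the functions $\mu$ of weight $-4$ with $\partial_+\mu=0$. Let $\mu$ be the standard complex Gaussian vector in this subspace of $L^2$, and let $\Em$ denote its expectation. Let $X_t$ be the deformation of $X$ by $t\mu$. Primes denote $t$-derivatives at $t=0$. The Weil--Petersson metric is K\"ahler \cite{Ah}, so $\cL F=\frac12\Em F''$ is a constant multiple of its Laplacian. With $|\nabla F|^2=\Em|F'|^2$,
\[
\EE_g[F_1\cL F_2]=-\tfrac12\EE_g[\Em F_1'F_2']
\]
for compactly supported $F_1$. The covariance of $\mu$ is the Poincar\'e series of the Bergman kernel
\begin{equation}\label{bergman}
\Em[\bar\mu(\zeta_0)\mu(\zeta)]=16b_0\,y_0^2y^2(\zeta_0-\bar\zeta)^{-4}\quad\text{on }\HH,\qquad b_0=\frac3{4\pi}.
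\end{equation}
This kernel and its derivatives are $O(e^{-2d})$. Also $\Em|\int\mu f|^2\le\|f\|_2^2$, by Bessel's inequality.

We keep $Y$ fixed and deform its framing. Since $\partial_+\mu=0$, the frame $(\partial_--t\mu\partial_+)/(1-t^2|\mu|^2)$ has the original Levi-Civita connection, and curvature $-1/(1-t^2|\mu|^2)$. The hyperbolic metric is obtained by a conformal factor $e^{2t^2\phi+O(t^3)}$, with $\phi=(\Delta+2)^{-1}|\mu|^2$; compare \cite{Wo1}. The area form therefore changes only at second order, and $D_t=D+tV+t^2W+O(t^3)$ with
\begin{equation}\label{VW}
V\psi=-i(\bar\mu\,\partial_-\psi_-,\ \mu\,\partial_+\psi_+),\qquad W=(|\mu|^2-\phi)D+(\text{a potential linear in }d\phi).
\end{equation}
On $\HH$ we have $\Em W=b_0D/2$. The symmetries $\sC,\sJ$ do not depend on $t$, so $V^\tau=V=-\sC V\sC$.

The first two variations of a geodesic segment of length $d$ with fixed endpoints solve inhomogeneous Jacobi equations. In negative curvature, the Dirichlet Jacobi operator has an inverse of norm $O((1+d)^2)$ on bounded functions. We deduce the following.
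\begin{itemize}
\item[(V)] The first two $t$-derivatives of distance and parallel transport between two points of $\HH$ at distance $d\ge1$ depend only on $\mu$ and $\phi$ along the segment. They and their spatial derivatives have all $\mu$-moments bounded by $O((1+d)^C)$.
\end{itemize}

Put $S[A]=\Em VAV$. The next operator describes the mean effect of the deformation on $\HH$.

\begin{proposition}\label{sigma}
Let $\Sigma=S[G_\HH(z)]-b_0D/2$ on $\HH$, with $z$ bounded and $0<\Im z\le1/4$. Then
\[
\Sigma=\sigma(z)+\Sigma_1(D-z),\qquad\sigma(z)=\frac i{2\pi}\Big(z^2+\frac14\Big),
\]
where $\Sigma_1$ is radial and $(\Sigma_1\psi)^\sharp\lesssim\sK\psi^\sharp$.
\end{proposition}

\begin{proof}
The operator $\Sigma$ is radial, with kernel $O(e^{-5d/2})$ at large distance. Cut it into pieces $\Sigma^{(j)}$ supported at distance $j+O(1)$. Each acts on solutions of $D\psi=z\psi$ by a scalar $\sigma^{(j)}=O(e^{-3j/2})$. Hence $(\Sigma^{(j)}-\sigma^{(j)})G_\HH$ is supported at distance at most $j+O(1)$, and for $j\ge1$ its $L^1$ norm is $O(e^{-j/2})$ by \eqref{decay}. Their sum is $\Sigma_1$.

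To compute $\sigma=\sum\sigma^{(j)}$, let $n=-iz$ and $\psi=y^{n+1/2}(1,1)$, so that $D\psi=z\psi$. Write $\mu=y^2h_2$, where $h_2,h_1,h_0$ are antiholomorphic and decaying, and $\partial_{\bar\zeta}h_j=h_{j+1}$. Substitution shows that the $L^2$ solution of $(D-z)u=(0,-i\mu\partial_+\psi_+)$ is
\[
u=-\frac{2n+1}4\,y^{n+1/2}h_0\,(1,1)+\frac1{2i}\,y^{n+3/2}h_1\,(n+1,n).
\]
By \eqref{bergman}, $\Em\bar\mu h_0=-\frac23b_0$, $\Em\bar\mu yh_1=\frac{2i}3b_0$ and $\Em\bar\mu y^2h_2=b_0$. This gives
\[
\Em[-i\bar\mu\,\partial_-u_-]=-\tfrac i6b_0(n-1)(4n+1)\,y^{n+1/2}.
\]
The other component is the same, by reflection. Subtracting $b_0z/2$ yields $\sigma=\frac i6b_0(1-4n^2)$.
\end{proof}

\section{Plan of the proof and first estimates}

\subsection{Plan of the proof}
Let $R=c_1\log g$. We take $c_1$ so small that each of the finitely many factors $e^{CR}$ below is at most $e^{R_0/100}$. For $\eta=\Im z>0$, let $G=(D-z)^{-1}$. Let $M$ be the Poincar\'e series of $G_\HH$, cut off smoothly between distances $R$ and $R+1$. We study
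\[
T=G-M .
\]
We have $(D-z)M=1+\cE$, where $\cE$ is radial and smooth, and $\cE^\sharp\lesssim e^{-R/3}$. Thus $T=-G\cE$ has a smooth kernel. For $\Im z<0$ we take adjoints.

In Section~\ref{s:local} we show that $T$ is small almost down to $\eta=1/g$. In Section~\ref{s:cum} we show that eigenspinors have Gaussian fourth moments. The matrix of $V$ then has the covariance of a Gaussian ensemble, and integration by parts on moduli space gives loop equations (Section~\ref{s:loop}). We solve them in Section~\ref{s:end}. From now on all triples are good.

\subsection{The evolution equation}
With $d=d(x,\gamma y)$, put
\[
\sN(x,y)=\sum_{\gamma:\,d\le R+C}e^{-(1/2+\eta)d},\qquad\varpi(x,y)=\sum_\gamma\cosh^{-2}d .
\]
Then $|M|\lesssim\sN$ away from the diagonal, and $S[T]^\sharp\lesssim\varpi T^\sharp$. Unfolding and (G3) give
\begin{equation}\label{N}
\sN\lesssim1,\qquad\int\sN(x,y)^2dy\lesssim\frac1\eta,\qquad\sN^2\lesssim\sum_{\gamma:\,d\le R+C}(1+d)^2e^{-d}.
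\end{equation}
Let $\iota=\min(\inj,R)$ and $\vartheta=(1+\iota)e^{-\iota}$. Let $\vartheta_1$ be the restriction of $\vartheta$ to $\{\inj<R\}$. Then $\vartheta\le\vartheta_1+e^{-R/2}$. By (G4), $\|\vartheta_1\|_q\lesssim_q\Lambda^{-1}$ for $q>2$, $\|\vartheta_1\|_2\le g^{o(1)}$, and $\|\vartheta_1\|_1\lesssim e^{2R}$.

The operator $\Theta=S[M]-\Em W-\Sigma$ measures the effect of short loops. It and its adjoint satisfy
\begin{equation}\label{Theta}
(\Theta\psi)^\sharp\lesssim\vartheta\,\sK\psi^\sharp .
\end{equation}
Indeed, $S[M]$ is a double Poincar\'e series. Its diagonal part is $\Sigma+b_0D/2$, truncated at distance $R$. In the other terms the two distances add up to at least $2\inj$, so these terms sum to $O(\vartheta\sum_\gamma e^{-3d/2})$. Finally $\Em|\mu|^2-b_0=O(e^{-2\iota})$, so $\Em\phi-b_0/2=O(e^{-\iota})$, with derivatives.

From $G'=-GVG$ and $\frac12G''=G(VGV-W)G$ we get
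\begin{equation}\label{LG}
\cL G=G(\Sigma+\Theta+S[T])G .
\end{equation}

\begin{proposition}\label{evol}
We have
\begin{align*}
T'&=-TVT-MVT-TVM-Z_1,\\
(\cL-\sigma\partial_z)T&=GS[T]G+G\Theta T+T\Theta M+\Sigma_1T-Z_2,
\end{align*}
where pointwise $\Em|Z_1|^2\lesssim\min(e^{CR},e^{-R/2}/\eta)$ and $|Z_2|\lesssim e^{-R/4}/\eta$.
\end{proposition}

\begin{proof}
By \eqref{LG} and Proposition~\ref{sigma}, the identities hold with $Z_1=M'+MVM$ and $Z_2=(\cL-\sigma\partial_z)M-\Sigma_1M-M\Theta M$. Differentiating $(D-z)M=1+\cE$ gives
\begin{gather*}
Z_1=M\cE'-\cE M',\\
Z_2=\Em\big[\tfrac12(M\cE''-\cE M'')-MVZ_1\big]+\sigma(\cE\,\partial_zM-M\partial_z\cE)+\Sigma_1M\cE .
\end{gather*}
By (V), these kernels are smooth and of size $O(e^{CR})$. Apart from the exponentially small tail of $\Sigma_1$, the quantities $\Em|Z_1(x,\cdot)|^2$ and $Z_2(x,\cdot)$ depend only on the ball $B(x,CR)$. They are linear in the covariance of $\mu$ and in $\Em\phi$ on this ball, with norm $O(e^{CR})$.

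Let $\tilde X$ be the quotient of $\HH$ by the cyclic (or trivial) group of (G3) at $x$, with its own Gaussian field. The balls of radius $R_0/4$ around $x$ in $X$ and $\tilde X$ are isometric. The two sets of covariance data differ by $O(e^{-R_0/8})$ on $B(x,CR)$. So, up to an error $O(e^{-R})$, it suffices to bound $Z_1$ and $Z_2$ on $\tilde X$.

On $\tilde X$ the same identities hold, and $T$ is the explicit sum of the tails of $G_\HH$ over the cyclic group. By \eqref{decay} and (V), the kernels $T^\sharp$, $\partial_zT$, $\cL T$ and $(\Em|T'|^2)^{1/2}$ are $O(e^{-R/3})$. Away from the diagonal, the rows of $G$, $M$ and $T^\sharp$ have $L^2$ norm $O(\eta^{-1/2})$, and $\|\vartheta_1\|_2\lesssim1$. We solve the two identities for $Z_1$ and $Z_2$, and bound each remaining term by the Bessel or Cauchy--Schwarz inequality.
\end{proof}

\subsection{A quantum ergodicity estimate}
The rows of $G$ are not locally square integrable, so we use $\hG=(D-i)^{-1}G$. Since $G=(z-i)\hG+(D-i)^{-1}$, we have
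\begin{equation}\label{TG}
|T|^2\lesssim|\hG|^2+\sN^2+\sK .
\end{equation}
Elliptic estimates for $(D-z)T=T(D-z)=-\cE$ bound $T^\sharp$ by local $L^q$ averages of $T$, plus $\cE^\sharp\lesssim\sN$.

\begin{lemma}\label{QE}
Suppose $\|T(z)\|_\infty\le\Lambda$. Let $\delta>0$, let $g$ be large in terms of $\delta$, and let $f\in L^2(Y)$.
\begin{enumerate}
\item The rows and columns of $\hG$ and $T^\sharp$ have $L^2$ norm $O(\eta^{-1/2})$.
\item There is a radial $Q=q(D)$ with bounded compactly supported kernel, depending only on $\delta$ and $\Re z$, with $q(\Re z)=1$ and the following property. If $\langle f\rangle=0$ and $|b|\le1/\delta$, then $\|\hG fU_bQ\|_\HS^2\le\delta^2\|f\|_2^2/\eta$. The same holds with $\bar Q$ in place of $Q$.
\item Let $H$ be $\hG$ or $\hG^*$. The function $p\mapsto(\hG fU_bH)(p,pb')$ has $L^2$ norm $O(\|f\|_2/\eta)$. If $\langle f\rangle=0$ and $|b|\le1/\delta$, this improves to $O((\delta/\eta+C_\delta)\|f\|_2)$.
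\end{enumerate}
\end{lemma}

\begin{proof}
Put $I=\eta\hG^*\hG=(D^2+1)^{-1}(\Im M+\Im T)$, and let $I_\HH=O(e^{-d/2})$ be the corresponding kernel on $\HH$. Writing $d_X$ for distance in $X$, (G3) gives
\[
|I|\lesssim\Lambda+(1+d_X)e^{-d_X/2},\qquad|I(p,pb)-I_\HH(b)|\lesssim_{b}\Lambda+\vartheta(p).
\]
The first bound, with \eqref{N} and \eqref{TG}, proves (1).

For (2), truncate $\Phi_{\Re z}$ at a large distance $L$ and normalise. This gives $Q$ with kernel $O(L^{-1}e^{-d/2})$. Then
\[
\eta\|\hG fU_bQ\|_\HS^2=\int_Y\int_{\mathsf G}\bar f(p)I(p,pa)f(pa)k(a)\,da\,dp ,
\]
where $k(a)\lesssim_\delta L^{-1}(1+|a|)e^{-|a|/2}$ in absolute value, and $k$ is supported in $|a|\le2L+2/\delta$. With $I_\HH$ in place of $I$, this is $O_\delta(\|f\|_2^2/L)$ by \eqref{gap}. The points with $\vartheta(p)\le\delta'$ contribute an error $O_{\delta,L}((\Lambda+\delta')\|f\|_2^2)$. The other points have measure $O_{\delta'}(1/\Lambda)$. There we take absolute values and use the first bound on $I$. Up to $O_{\delta,L}(\Lambda)$, the kernel is dominated by the truncated Poincar\'e series of $C_\delta L^{-1}(1+d)^3e^{-d}$. Applying \eqref{gap} to $|f|$ bounds the contribution by $(C_\delta/L+o(1))\|f\|_2^2$. Choose $L$, then $\delta'$, then $g$.

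For (3), pair with $f_1\in L^2(Y)$ to get $\Tr(f_1\hG fU_bHU_{b'}^{-1})$. By (1), $\|f_1\hG\|_\HS\lesssim\eta^{-1/2}\|f_1\|_2$, and similarly for $f$ and $H$. This proves the first bound. For the second, split $H=QH+(1-Q)H$ and apply (2) to the first part. The multiplier of the second part is $O_\delta((1+\lambda^2)^{-1})$, so its rows are $O_\delta(1)$ in $L^2$.
\end{proof}

\section{The local law}\label{s:local}

Fix a small $t_0>0$. For small $\xi>0$ let
$\Omega=\{|\Re z-E|\le t_0,\ g^{\xi-1}\le\Im z\le t_0\}$.

\begin{proposition}\label{local}
There are $c>0$ and a function $0\le\mathfrak u\le1$ in $H_0^1(\{\chi>0\})$, both independent of $\xi$, with $\limsup_g\EE_g[1-\mathfrak u]\le C\ell_0$, $\EE_g|\nabla\mathfrak u|^2\lesssim1$, and the following property. Let $\mathcal B$ be the event that, for $\varepsilon_1$ or $\varepsilon_2$, the bound
\begin{equation}\label{LL}
\|T(z)\|_\infty\le g^{\xi/4}\big((g\eta)^{-1/2}+g^{-c}\big)
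\end{equation}
fails somewhere in $\Omega$. Then $\EE_g[\mathfrak u\mathbf 1_{\mathcal B}]\le g^{-A}$ for every fixed $A$ and large $g$.
\end{proposition}

\subsection{Drift and quadratic variation}
Fix a large even integer $r$, and put
\[
w=1+\frac{\varpi}{\Lambda\eta},\qquad\|B\|_w^r=\iint_{X\times X}|B|^rw,\qquad\Psi=g^{4/r}\big((g\eta)^{-1/2}+g^{-c}\big),
\]
with $c\le c_1/4$. Note that $\|B\|_w\le g^{3/r}\|B\|_\infty$ and $\|T^\sharp\|_w\lesssim\|T\|_w+\Psi$. Call a rate $\varrho(\eta)$ \emph{negligible} if, for every $\delta>0$, it is at most $\delta/\eta+\Lambda^{-C_\delta}$ for large $g$. Any rate $\Lambda^{-C}\eta^{-a}$ with $a<1$ is negligible.

\begin{lemma}\label{rates}
Suppose $\|T\|_\infty\le\Lambda$ at $z$ and at some point at distance $\Lambda^{1/2}\eta$ from $z$. Then, for a negligible $\varrho$,
\[
\|(\cL-\sigma\partial_z)T\|_w\le\varrho\,(\|T\|_w+\Psi),\qquad\|(\Em|T'|^2)^{1/2}\|_w^2\le\varrho\,(\|T\|_w+\Psi)^2 .
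\]
\end{lemma}

\begin{proof}
We treat the terms of Proposition~\ref{evol}. The terms $Z_1,Z_2$ are absorbed by $\Psi$.

\emph{Terms with a power to spare.} For these we bound $\|\cdot\|_w$ by $C(\Lambda\eta)^{-1/r}$ times the unweighted norm. This handles $\Sigma_1T$. By Bessel's inequality,
\[
\Em|MVT|^2(x,y)\lesssim\int(\sN^2+\sK)(x,v)\,T^\sharp(v,y)^2\,dv .
\]
The mean of $T^\sharp(\cdot,y)^2$ is $O(1/(g\eta))$, so it is absorbed by $\Psi$. On the remainder the kernel is bounded in $L^{r/2}$, by \eqref{N} and \eqref{gap}. The term $TVM$ is symmetric.

Next, $G\Theta T=\hG(D-i)\Theta T$. In \eqref{Theta}, the part $e^{-R/2}$ of $\vartheta$ contributes $O(e^{-R/2}/\eta)$ pointwise. For the part $\vartheta_1$, interpolation gives $\|\hG\|_{2\to r}\lesssim\eta^{-1/2-1/r}$. Also $\|\vartheta_1\sK T^\sharp(\cdot,y)\|_2\lesssim\|\vartheta_1\|_q\|T^\sharp(\cdot,y)\|_r$, where $1/q=1/2-1/r$. The resulting rate is negligible. The term $T\Theta M$ is treated in the same way, using $\|M\|_{2\to2}\lesssim\eta^{-2}$. This last bound holds because the spectrum of $D$ is real, where spherical functions are $O((1+d)e^{-d/2})$.

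\emph{The term $TVT$.} We have $\Em|TVT|^2(x,y)\lesssim\int|T(x,v)|^2T^\sharp(v,y)^2dv$. For the part $1$ of the weight, use \eqref{TG} and split off the mean as above. On functions of mean zero, the kernel $|\hG|^2$ has negligible norm in $L^2$, by Lemma~\ref{QE}(3). Its norm in $L^\infty$ is $O(1/\eta)$. So its norm in $L^{r/2}$ is negligible. For the other part of the weight, H\"older's inequality and $|T|\le\Lambda$ give
\[
\int|T(x,v)|^2T^\sharp(v,y)^2dv\lesssim\eta^{-1}(\eta\Lambda^2)^{2/r}\|T^\sharp(\cdot,y)\|_r^2 .
\]
After integration against $\varpi/(\Lambda\eta)$, the rate is $\Lambda^{2/r}/\eta$.

\emph{The term $GS[T]G$.} It equals $\hG S_h\hG$, where $S_h=(D-i)S[T](D-i)$ is $\tau$-invariant, with kernel $\varpi h$ and $|h|\lesssim T^\sharp$. Extend $h\mapsto\hG S_h\hG$ linearly to all $h$ by symmetrising under $\tau$. By Lemma~\ref{QE}(1), this map has norm $O(1/\eta)$ on $L^\infty$. It has norm $O(\eta^{-3/2})$ from $L^2(\varpi)$ to $L^2(X\times X)$, because $\|\hG S_h\hG\|_\HS\lesssim\eta^{-1}\|S_h\hG\|_\HS$. Since $\|h\|_{L^r(\varpi)}\lesssim(\Lambda\eta)^{1/r}\|T^\sharp\|_w$, interpolation gives the rate $\Lambda^{1/r}/\eta$ for the part $1$ of the weight.

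For the other part it suffices, again by interpolation, to show that the map has negligible norm on $L^2(\varpi)$. Write $S_h=\int\cosh^{-2}|b|\,f_bU_b\,db$, with $f_b(p)=h(p,pb)$. The weight is integrable, so by the first bound of Lemma~\ref{QE}(3) we may assume $|b|\le1/\delta$. The second bound handles $f_b-\langle f_b\rangle$.

The means $\langle f_b\rangle$ leave a convolution operator $\varphi_1(D)+\varphi_2(D)\sC$. Its multipliers are bounded and Lipschitz, with constants $O_\delta(\cA^{-1/2}\|h\|_{L^2(\varpi)})$. By $\tau$-invariance, \emph{$\varphi_2$ is odd}; this is essential at $E=0$. Normalise the constants to be $1$. Then $\hG\varphi_2(D)\sC\hG$ and $(\varphi_1(D)-\varphi_1(\Re z))\hG^2$ have multipliers $O(\sum_\pm|\lambda\pm z|^{-1}(1+|\lambda|)^{-3})$, so their kernels are $O(\eta^{-1/2})$.

It remains to bound $\hG^2=(D-i)^{-2}(\partial_zT+\partial_zM)$. The kernel of $(D-i)^{-2}T$ is $O(\Lambda)$ at the two given points. Its second $z$-derivative is $O(\eta^{-2})$ between them, by Lemma~\ref{QE}(1). Its first derivative is therefore $O(\Lambda^{1/2}/\eta)$. Hence the kernel of $\hG^2$ is $O(\Lambda^{1/2}/\eta+1)$, which is negligible.
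\end{proof}

\subsection{Proof of Proposition \ref{local}}
Run the diffusion $X_t$ generated by $\cL$ from the law $\PP_g$, and kill it when it leaves $\{\chi>0\}$. (We may work on a finite manifold cover of the orbifold.) By symmetry, its density at time $t_0$ is $\mathfrak u=e^{t_0\cL}1$, with Dirichlet boundary conditions. The spectral theorem gives $\EE_g|\nabla\mathfrak u|^2\lesssim1/t_0$, and
\[
\EE_g\mathfrak u\ge\EE_g[\chi e^{t_0\cL}\chi]\ge\EE_g[\chi^2-t_0|\nabla\chi|^2].
\]
Lemma~\ref{good} then bounds $\EE_g[1-\mathfrak u]$.

For $z\in\Omega$, solve $\dot z_t=-\sigma(z_t)$ with $z_{t_0}=z$. Then $\eta_t=\Im z_t$ decreases at a speed comparable to $1$, and $\eta_0\asymp1$. Initially
\[
|T|=|\hG(D-i)\cE|\lesssim e^{-\eta_0R},
\]
so $\|T\|_w\le\Psi$ if $c$ is small enough. Stop the process when $\|T(z_t)\|_\infty$ reaches $\Lambda$ for some $z\in\Omega$. The set of all $z_t$ is connected with diameter $\asymp1$, so Lemma~\ref{rates} applies until then.

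Let $F=\|T\|_w^r$. By (V), $(\Em|w'|^2)^{1/2}+|\cL w|\lesssim\log^C(1/(\Lambda\eta))\,w$. The variation of the area form contributes $O(F)$ to $\cL F$. So Lemma~\ref{rates} and H\"older's inequality give
\[
(\cL+\partial_t)F(X,z_t)\le(\varrho+|\dot\eta_t|/\eta_t)(F+\Psi^r),
\]
with $\varrho$ negligible and $\Psi$ evaluated at the final point $z$. The total integral of this rate is at most $(1+o(1))\log g$.

Apply It\^o's formula and the maximal inequality for nonnegative supermartingales, on a $g^{-10}$-net of $\Omega$. Outside probability $g^{-A}$, we get $\|T(z_t)\|_\infty\le g^{(A+30)/r}\Psi$ for all $z\in\Omega$, up to the stopping time. For $r$ large in terms of $A$ and $\xi$, this is below both $\Lambda/2$ and the right side of \eqref{LL}. So the process is not stopped before it is killed or reaches time $t_0$, and the proposition follows. \qed

\medskip
Let $\PP'$ be the probability measure proportional to $\mathfrak u^2\PP_g$. For smooth functions $F_1,F_2$, integration by parts gives
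\begin{equation}\label{IBP}
\big|\EE'[F_1\cL F_2+\tfrac12\Em F_1'F_2']\big|\lesssim\EE'[|F_1|^2|\nabla F_2|^2]^{1/2}.
\end{equation}
All quantities below are bounded by fixed powers of $g$. We may therefore discard $\mathcal B$ in expectations, and we assume \eqref{LL} from now on. Let $(\psi_j)$ be an orthonormal eigenbasis of $D$. By Lemma~\ref{QE}(1) and elliptic estimates,
\begin{equation}\label{dens}
\sum_{|\lambda(\psi_j)-E|\le L}\psi_j^\sharp(x)^2\lesssim L\qquad(g^{\xi-1}\le L\le1).
\end{equation}

\section{Bound on the fourth cumulant}\label{s:cum}

Fix a smooth self-adjoint radial operator $q_0(D)$, supported in $d\le1$, with $q_0(E)=1$. Let $\partial$ stand for a projection onto weight $\pm1$, possibly followed by $\partial_+$ or $\partial_-$. A \emph{probe} is an operator $l=U_b\partial q_0(D)$ with $|b|\le R/4$, acting on $\cH_1$ or $\cH_2$. The conjugate of $l\psi$ is $\pm\bar l\sJ\psi$ for another probe $\bar l$. Given four probes, put $f_i=l_i\psi_i$ and
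\[
\kappa(\psi_1,\dots,\psi_4)=\langle f_1f_2f_3f_4\rangle-\langle f_1f_2\rangle\langle f_3f_4\rangle-\langle f_1f_3\rangle\langle f_2f_4\rangle-\langle f_1f_4\rangle\langle f_2f_3\rangle .
\]
Let $K_0=g^{c_2}$, where $c_2$ is much smaller than $c_1$ and than the exponent $c$ in \eqref{LL}. Let $\cW_e\subset\cH_e$ be the spectral subspace $|D-E|\le K_0^{1/8}/\cA$.

\begin{proposition}\label{cum}
Uniformly in the probes, the restriction of $\kappa$ to these subspaces satisfies $\EE'\|\cA^2\kappa|_\cW\|_\HS^2\lesssim g^{-c}$.
\end{proposition}

Eigenspinors have typical size $\cA^{-1/2}$, so $\cA^2$ is the natural normalisation. We shall prove that a weighted mean square of $\kappa$ is almost independent of the scale.

\subsection{The weighted norm}
Let $v_0=g^{-1/20}$, let $\Pi$ project on $|D-E|\le v_0$, and put
\[
A(\eta)=\int_0^{v_0}\Im G(E+i\eta+iv)\,v^{\xi-1}dv .
\]
On the range of $\Pi$, we have $A(\eta)\asymp|D-E-i\eta|^{\xi-1}$. Also $\|A(\eta)\|\lesssim1/\eta$, and the kernel of $lA(\eta)l^*$ is bounded. Take $\eta_1\le\eta_2=\eta_3=\eta_4$, with $K_i=\cA\eta_i\in[K_0^{1/8},2K_0]$. Identify $\kappa$ with its Riesz representative, and put
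\[
A_i=A(\eta_i),\qquad F=\big\langle(A_1\otimes A_2\otimes A_3\otimes A_4)\kappa,\kappa\big\rangle .
\]
Equivalently, $F$ is the mean of $|\kappa|^2$ on independent Gaussian spinors with covariances $A_i$. Averaging first over $\psi_1$ gives
\begin{equation}\label{init}
F\lesssim\|A_1\|/\cA\lesssim1/K_1 .
\end{equation}
Let $F_=$ be the sum, over pairs $k<m$, of the same quantity for the probes $(l_k,l_m,\bar l_k,\bar l_m)$ with all four scales equal to $\eta_2$. Write $\sigma(E)=i\sigma_0$, so that $\sigma_0>0$.

\begin{lemma}\label{flow}
For every $\delta>0$ and large $g$, we have $|\nabla F|\lesssim e^{CR}\eta_1^{-1/2}$ and
\[
\big|\cL F-\sigma_0(\partial_{\eta_1}+\partial_{\eta_2})F\big|\le\eta_1^{-1}\Big(\delta F+C_\delta\,g^{2\xi}K_2^{-2}\big(F_=^{1/2}+K_2^{-2}\big)\Big).
\]
\end{lemma}

\begin{proof}
\emph{Step 1: reductions.} The function $F$ is a combination of averages of products of four kernel values $(l_iA_il_i^*)(p,q)$. These are matrix coefficients of $A_i$ between smooth bump functions. By Bessel's inequality and Lemma~\ref{QE}(1), such a coefficient of $GVG$ has $\mu$-moments $O(\eta^{-1/2})$. The first two variations of the bumps and of the measure are $O(e^{CR})$, by Gronwall's lemma for the flow $U_b$. This bounds $\nabla F$. It also shows that all terms of $\cL F$ in which a probe or the measure is differentiated are $O(e^{CR}\eta_1^{-1/2})$.

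In the other terms we insert $\Pi$ on both sides of each differentiated $A_i$. Since $\|(1-\Pi)G\|\le1/v_0$, the error is $O(v_0^{-2}\eta_1^{-1/2})$. All these errors are below $\eta_1^{-1}K_2^{-4}$.

\emph{Step 2: one differentiated factor.} By \eqref{LG},
\[
(\cL-\sigma_0\partial_\eta)A=\int_0^{v_0}\Im(G\,\Xi\,G)\,v^{\xi-1}dv,\qquad\Xi=\Sigma-\sigma(E)+\Theta+S[T].
\]
We claim that $\|\Pi\,\Xi\,\Pi\|=o(1)$. For $\Sigma-\sigma(E)$ use Proposition~\ref{sigma}, and for $S[T]$ use \eqref{LL}. For $\Theta$, \eqref{Theta} and \eqref{dens} give the bound $O(e^{-R/2}+v_0\|\vartheta_1\|_1)$. Since $GG^*\le\Im G/\eta$, the compressed operator lies between $\pm o(1)A/\eta$. These terms contribute $o(F/\eta_1)$.

\emph{Step 3: a restriction estimate.} For a tensor $Z$ in two spinor variables, let $\Res Z(p)=(\partial\otimes\partial)Z(p,pb)$, where the two operators $\partial$ may differ. Put $\omega_i=\Pi(\eta_i/|D-E-i\eta_i|)^{1/3}$. Uniformly in $b$,
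\begin{equation}\label{res}
\|\Res(\omega_i\otimes\omega_j)Z\|_2\lesssim(\eta_i\eta_j)^{1/4}\|Z\| .
\end{equation}
By duality, this is a Hilbert--Schmidt bound for $\omega_i\partial^*fU_b\partial\bar\omega_j$. It follows from H\"older's inequality for Schatten norms, since by \eqref{dens}
\[
\big\||f|^{1/2}\partial\omega_i\big\|_4^4\le\Tr\big(|f|^2(\partial\omega_i^2\partial^*)^2\big)\lesssim\eta_i\|f\|_2^2 .
\]
Suppose that $\Res$ contains no derivative, $b$ is bounded, and $i<j$. Then \emph{after subtracting the mean of $\Res$, the constant in \eqref{res} is $o(1)$}. Indeed, the part of $\omega_i$ with $|D-E|>L\eta_i$ gains a factor $L^{-1/12}$ in the argument above. The remaining part is $\eta_i\hG(E+i\eta_i)$ times an operator of norm $O_L(1)$. Also $\omega_j$ is $Q$ times a bounded operator. So Lemma~\ref{QE}(2) applies, with $\delta$ small in terms of $L$.

\emph{Step 4: two differentiated factors.} Let $i<j$ be the differentiated indices and $k,m$ the other two. Let $\tilde\kappa$ be $\kappa$ with $A_k^{1/2}$ and $A_m^{1/2}$ applied. Write $G_i$ for $\Pi G(E+i\eta_i+iv_i)$ or its adjoint. We must bound
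\[
\iint\big|\Em\big\langle(V\otimes V)Z,Z^\circ\big\rangle\big|\,(v_iv_j)^{\xi-1}dv_idv_j,\qquad Z=(G_i\otimes G_j)\tilde\kappa,\quad Z^\circ=(G_i^*\otimes G_j^*)\tilde\kappa .
\]
We can factor $G_i=\omega_iB_iA_i^{1/2}$, with $\|B_i\|\lesssim m_i=\eta_i^{-1/3}(\eta_i+v_i)^{-1/6-\xi/2}$. Note that
\[
\int m_i^2v_i^{\xi-1}dv_i\lesssim\eta_i^{-1},\qquad\int m_iv_i^{\xi-1}dv_i\lesssim\eta_i^{-1/2}.
\]
By \eqref{bergman} and \eqref{VW}, the Gaussian expectation is a sum of two integrals over $b$, with weight $O(e^{-2|b|})$, of $\langle\Res Z,\Res Z^\circ\rangle$. The restriction of $Z^\circ$ contains no derivative. By Step 3, large $b$ and the part of $\Res Z^\circ$ of mean zero contribute at most $\delta F/(20\sqrt{\eta_i\eta_j})$.

It remains to treat $\langle\Res Z^\circ\rangle$ for bounded $b$. It vanishes if the probes $l_i,l_j$ belong to different spin structures. Otherwise it is $\cA^{-1}$ times the contraction of $\tilde\kappa$ with the kernel of an operator $Z_0$. Since $\bar D=-D=\sC D\sC$, this $Z_0$ is a sum of at most two operators $\Pi G(z_i)G(z_j)\Phi$. Here $\Re z_i=\Re z_j=E$, $|\Im z_i|\ge\eta_i$, $|\Im z_j|\ge\eta_j$, and $\Phi$ is a bounded convolution operator of bounded range. By the definition of $\kappa$, the contraction equals
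\[
\big\langle(\beta-\langle\beta\rangle)f_kf_m\big\rangle-(\text{two pairings}),\qquad\beta(p)=(l_i\otimes l_j)Z_0(p,p).
\]

Removing $\Pi$ changes $\beta$ by $O(v_0^{-2})$. The product $G(z_i)G(z_j)$ is a divided difference of $G=M+T$. The contribution of $M$ is constant on $\{\inj>2R\}$, and $O(1/\eta_j)$ on the complement, which has area $O(e^{5R})$. By \eqref{LL} and Cauchy's estimate, we conclude that
\[
\big\langle|\beta-\langle\beta\rangle|^2\big\rangle^{1/2}\lesssim g^\xi K_i^{-1/2}\eta_j^{-1}.
\]
The covariance form of $f_kf_m$ is the cumulant for the probes $(l_k,l_m,\bar l_k,\bar l_m)$ plus two pairings. Since $A_1\le(\eta_2/\eta_1)A_2$, its operator norm with the weights $A_k,A_m$ is $O(\Upsilon)$, where
\[
\Upsilon=\frac{\eta_2}{\min(\eta_k,\eta_m)}\big(F_=^{1/2}+K_2^{-2}\big).
\]
The two pairings in the contraction have weighted norm
\[
O\big(\cA^{-2}\|Z_0\|_\HS(\eta_k\eta_m)^{-1/2}\big)=O\big(K_i^{-1/2}\eta_j^{-1}(K_kK_m)^{-1/2}\big).
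\]
So the whole contraction has norm $O(g^\xi K_i^{-1/2}\eta_j^{-1}\Upsilon^{1/2})$. We pair it with $\Res Z$ using \eqref{res}, and integrate in $v_i,v_j$. The result is at most a constant times
\[
(K_iK_j)^{-1/4}g^\xi K_i^{-1/2}\eta_j^{-1}(\Upsilon F)^{1/2}\le\eta_1^{-1}g^\xi K_2^{-1}\big(F_=^{1/2}+K_2^{-2}\big)^{1/2}F^{1/2}.
\]
Young's inequality finishes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{cum}}
By \eqref{IBP} with $F_1=1$, the term $\EE'\cL F$ can be absorbed in the error of Lemma~\ref{flow}. First take all $K_i$ equal to $K$, and let $y(K)$ be the supremum of $\EE'F$ over all probes. Integrating the lemma gives
\[
y(K)\le y(2K_0)+C\int_K^{2K_0}\big(\delta\,y(L)+C_\delta g^{4\xi}L^{-4}\big)\frac{dL}L .
\]
Choose $\delta$ small in terms of $\xi$. By \eqref{init} and Gronwall's lemma, $y(K)\lesssim g^{5\xi}/K_0$ for $K\ge K_0^{1/4}$.

Now take $K_1=K_0^{1/8}+L$ and $K_2=K_0^{1/4}+L$, and let $L$ decrease from $K_0$ to $0$. The bound on $y$ controls $F_=$, and the same argument gives $\EE'F\lesssim g^{C\xi}/K_0$ at $L=0$. At these scales,
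\[
F\gtrsim g^{-4\xi}K_1^{-1}K_2^{-3}\,\|\cA^2\kappa|_\cW\|_\HS^2,\qquad K_1K_2^3=K_0^{7/8}.
\]
The proposition follows for $\xi$ small. \qed

\section{The loop equations}\label{s:loop}

Let $\sn=\pi\cA\rho(E)$; at $E=0$ this is $g-1$. For $w$ in a compact subset of $\mathbb C\setminus\RR$, with $\pm$ the sign of $\Im w$, put
\[
z=E+\frac w\sn,\qquad s(w)=\frac{\Tr T(z)}{2\sn}\pm i,\qquad s[w,w_1]=\frac{s(w)-s(w_1)}{w-w_1}.
\]
Let $\mathbf 1_0$ be $1$ if $E=0$ and $0$ otherwise. In this section $\xi$ is small enough that factors $g^{C\xi}$ are absorbed by errors $g^{-c}$.

\subsection{Reduction to a window}
Let $K_*=K_0^{1/16}$ and $z_*=E\pm iK_*/\sn$. Let $T_\cW(z)$ be the restriction of $G(z)-G(z_*)$ to $\cW$.

\begin{lemma}\label{window}
We have $T(z)^\sharp\lesssim g^{2\xi}$ and $(T(z)-T_\cW(z))^\sharp\lesssim g^{-c}$. Moreover
\begin{equation}\label{sg}
s(w)=\sum_x\Big(\frac1{x-w}-\frac x{x^2+K_*^2}\Big)+O(g^{-c}),
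\end{equation}
where $x$ runs over the eigenvalues of $\sn(D-E)$ on $\cW$, with multiplicities halved.
\end{lemma}

\begin{proof}
The multipliers of $\cE$ and $\partial_z\cE$ are $O(R^C)$ and decay rapidly in $\lambda$. So outside $\cW$, the multiplier of $T(z)-T(z_*)$ is $O(R^C|z-z_*||\lambda-E|^{-2})$, with rapid decay. By \eqref{dens}, this part contributes $O(R^CK_*/K_0^{1/8})$. On $\cW$, the multiplier of $M(z)-M(z_*)$ is $O(R^C|z-z_*|)$. Also $T(z_*)^\sharp\lesssim g^{-c}$ by \eqref{LL}. This proves the second claim, and the first follows from \eqref{dens}.

For \eqref{sg} it remains to see that $\sum_xK_*/(x^2+K_*^2)=1+O(g^{-c})$. Take the trace of $q_0(D)\Im G(z_*)$ and write $G=M+T$. Off a set of area $e^{CR}$, the term $M$ gives the same value as on $\HH$. So the trace is $\pm2\sn(1+O(g^{-c}))$. The eigenvalues outside $\cW$ are removed using \eqref{dens}.
\end{proof}

\subsection{The covariance of the perturbation}
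For unit vectors $\psi_1,\dots,\psi_4\in\cW_e$, put
\[
\mathcal Q(\psi_1,\psi_2)=\langle\psi_1,\psi_4\rangle\langle\psi_3,\psi_2\rangle+\langle\sJ\psi_2,\psi_4\rangle\langle\psi_3,\sJ\psi_1\rangle .
\]
This is the covariance of the GSE.

\begin{lemma}\label{cov}
With $\gamma_0=\sigma_0/(2\pi\rho(E))$,
\[
\cA\,\Em\langle V\psi_1,\psi_2\rangle\langle V\psi_3,\psi_4\rangle=\gamma_0\big(\mathcal Q(\psi_1,\psi_2)-\mathbf 1_0\,\mathcal Q(\sC\psi_1,\sC\psi_2)\big)+\mathrm{err}.
\]
If instead $\psi_1,\psi_2\in\cW_1$ and $\psi_3,\psi_4\in\cW_2$, the main term is absent. In both cases $\EE'\sup|\mathrm{err}|\lesssim g^{-c}$.
\end{lemma}

\begin{proof}
By \eqref{bergman}, the left side is a sum of two integrals over $b$, with weight $O(e^{-2|b|})$, of
\[
\cA^2\big\langle\partial\psi_1\cdot\overline{\partial\psi_2}\cdot U_b\partial\psi_3\cdot\overline{U_b\partial\psi_4}\big\rangle .
\]
By \eqref{dens} we may assume $|b|\le R/4$ and insert $q_0(D)$. By Proposition~\ref{cum} we may then replace the average by its three pairings. The pairing $(12)(34)$ vanishes, since its factors have weight $\pm4$. For different spin structures the other two vanish as well.

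Otherwise, each average of two factors is a matrix coefficient of some $\varphi_1(D)+\varphi_2(D)\sC$. On $\cW$ we may freeze the multipliers at $\pm E$, and the term with $\sC$ vanishes unless $E=0$. We obtain a linear combination, with coefficients independent of $X$, of the two terms of $\mathcal Q$ with optional factors $\sC$ inserted.

The left side is invariant under exchanging $(\psi_1,\psi_2)$ with $(\psi_3,\psi_4)$, and under $(\psi_1,\psi_2)\mapsto(\sJ\psi_2,\sJ\psi_1)$. At $E=0$ it changes sign under $(\psi_1,\psi_2)\mapsto(\sC\psi_1,\sC\psi_2)$. Averaging over these symmetries gives the stated form, for some constant $\gamma_0$.

To find it, take $\psi_1=\psi_4$ and $\psi_2=\psi_3$ to be eigenspinors with distinct positive eigenvalues. Then only one pairing remains. It replaces the kernel $\cA\,\psi_2\otimes\bar\psi_2$ by its average over $Y$, which is $\Phi_E/(2\rho(E))$ up to a negligible error. So $\gamma_0$ is the multiplier at $E$ of $S[\Phi_E]/(2\rho(E))$ on $\HH$. Taking the jump across the real axis in Proposition~\ref{sigma}, the multiplier of $S[\Phi_E]$ at $E$ is $\sigma_0/\pi$.
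\end{proof}

\subsection{Integration by parts}
Let $F$ be a smooth function of finitely many values $s(w_j)$, for both spin structures. Assume that $F$ and its gradient grow at most polynomially. We take the set $\{w_j\}$ closed under conjugation and use Wirtinger derivatives. Below, $s$ refers to $\varepsilon_1$.

\begin{proposition}\label{loop}
As $g\to\infty$, the $\PP'$-expectation of
\begin{equation}\label{LE}
F\cdot\Big(s(w)^2+1-\frac{\partial_ws(w)}2+\mathbf 1_0\frac{s(w)}{2w}\Big)+\frac12\sum_j\frac{\partial F}{\partial s(w_j)}\,\partial_{w_j}\big(s[w,w_j]+\mathbf 1_0\,s[w,-w_j]\big)
\end{equation}
tends to zero.
\end{proposition}

\begin{proof}
We apply \eqref{IBP} to $F$ and $f=-\int_z^{z_*}\Tr T(\zeta)\,d\zeta$. On the segment of integration, $T^\sharp\lesssim g^{2\xi}$, and the rows of $\hG$ and $T^\sharp$ have squared $L^2$ norm $O(g^{4\xi}/\eta)$.

Take the trace in Proposition~\ref{evol}, and note that
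\[
\Tr(GS[T]G)=\tfrac12\partial_z\Tr(S[T]T)+\Tr(S[T]\partial_zM).
\]
The last term and the traces of $G\Theta T$, $T\Theta M$, $\Sigma_1T$ and $Z_2$ are $O(\cA g^{-c}/\eta)$. Integrating, and using \eqref{LL} at $z_*$, we get
\[
\cL f=\pm i\sigma_0\Tr T(z)+\tfrac12\Em\Tr(VT(z)VT(z))+O(\cA g^{-c}).
\]
Similarly $\Tr T'=-\partial_z\Tr(VT)+O(\cA e^{CR})$ in $L^2(\mu)$. Hence, up to $O(\cA^{1/2}g^{-c})$ in $L^2(\mu)$,
\[
f'=-\Tr(VT(z)),\qquad s(w_j)'=-\tfrac12\partial_{w_j}\Tr(VT(z_j)).
\]
In particular $|\nabla f|\lesssim\cA^{1/2}g^{2\xi}$, so the right side of \eqref{IBP} is $o(\cA)$.

By Lemma~\ref{window} we may replace $T$ by $T_\cW$, whose trace norm is $O(\cA g^{2\xi})$. Then Lemma~\ref{cov} applies. We use $T_\cW^\tau=T_\cW$ and, at $E=0$, the identities $\Tr(\sC T_\cW)=0$ and $\sC T_\cW(z)\sC=-T_\cW(-z)$. Up to $O(\cA g^{-c})$ in $L^1(\PP')$, this gives
\begin{align*}
\Em\Tr(VT(z)VT(z))&=\frac{\gamma_0}\cA\Big((\Tr T_\cW(z))^2-\Tr T_\cW(z)^2+\mathbf 1_0\Tr T_\cW(z)T_\cW(-z)\Big),\\
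\Em\Tr(VT(z))\Tr(VT(z_j))&=\frac{2\gamma_0}\cA\Big(\Tr T_\cW(z)T_\cW(z_j)+\mathbf 1_0\Tr T_\cW(z)T_\cW(-z_j)\Big).
\end{align*}
The second covariance is negligible when $T(z_j)$ belongs to $\varepsilon_2$.

By Lemma~\ref{window}, $\Tr T_\cW(z)=2\sn(s(w)\mp i)$ and $\Tr T_\cW(z)T_\cW(z_j)=2\sn^2s[w,w_j]$, up to negligible errors. Finally $\sigma_0=2\sn\gamma_0/\cA$, and $(s\mp i)^2\pm2i(s\mp i)=s^2+1$. Dividing \eqref{IBP} by $2\gamma_0\sn^2/\cA$ gives \eqref{LE}.
\end{proof}

\section{Identification of the limit}\label{s:end}

\subsection{Limits of the Stieltjes transform}
A \emph{particle-generated} function is a Nevanlinna function whose representing measure is a locally finite sum of unit point masses. Such functions satisfy $|\partial_ws|\le|s|/|\Im w|$. For $w_j\in\{\pm w,\pm\bar w\}$, the terms $\partial_{w_j}s[w,w_j]$ in \eqref{LE} are $O(|s(w)|/|\Im w|^2)$. The sum in \eqref{sg} is particle-generated. So taking $F=s(w)^{m-2}s(\bar w)^m$ in Proposition~\ref{loop} shows that all moments of $s(w)$ stay bounded as $g\to\infty$. The limiting bounds are uniform in $|\Im w|\ge1$.

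Hence $s$ is tight for locally uniform convergence. Every subsequential limit is particle-generated, has all moments, and gives expectation zero to \eqref{LE}. Its poles are the vague limit of the rescaled eigenvalues. We call a random function with the first three of these properties a \emph{solution}.

For $E>0$ we use the theorem of Bourgade and Huang \cite{BH}, with $\beta=4$. It states that \emph{if a random particle-generated function has all moments, and \eqref{LE} with $\mathbf 1_0=0$ has expectation zero for all monomials $F$, then its poles have the law of $\mathrm{Sine}_4$}.

\subsection{Uniqueness at the hard edge}
Let $E=0$. Nonzero eigenvalues come in pairs $\pm x$, so every limit has the form
\begin{equation}\label{form}
s(w)=aw-\frac\nu w+\sum_j\frac{2w}{x_j^2-w^2},\qquad a\ge0,\quad0\le x_1\le x_2\le\cdots.
\end{equation}

\begin{proposition}\label{unique}
For a solution of the form \eqref{form}, $x_1>0$ almost surely, and the law of $(x_j)$ depends only on $\nu$.
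\end{proposition}

\begin{proof}
\emph{Step 1: density.} Taking $F=\overline{s(iv)^2+1}$ and $w=iv$ gives $\EE|s(iv)-i|^2=O(1/v)$. The function $v\Im s(iv)$ is increasing. So the Borel--Cantelli lemma along geometric sequences gives $s(iv)\to i$ almost surely. Hence $a=0$, and $x_j\sim\pi j$ by Karamata's Tauberian theorem for the Stieltjes transform.

\emph{Step 2: conditional laws.} For an odd function $\varphi$, let $\partial_\varphi$ be the derivative along $\dot x_j=\varphi(x_j)$, and put
\[
\dv\varphi=\sum_j\Big(\frac{d\varphi}{dx}(x_j)+(1+4\nu)\frac{\varphi(x_j)}{x_j}\Big)+8\sum_{j<k}\frac{x_j\varphi(x_j)-x_k\varphi(x_k)}{x_j^2-x_k^2}.
\]
Let $\varphi_w(x)=x/(x^2-w^2)$. Expanding \eqref{LE} and using $\nu^2=\nu$, the loop equation becomes
\begin{equation}\label{stein}
\EE[F(\dv\varphi_w-1)+\partial_{\varphi_w}F]=0 .
\end{equation}
Locally in $w$, $|s(w)|\lesssim|s(i)|/|\Im w|$. We may therefore integrate \eqref{stein} against $\bar\partial$ of an almost analytic extension. This gives $\EE[F\dv\varphi+\partial_\varphi F]=0$ for every odd $\varphi\in C_c^\infty(\RR)$. By the same representation, $F$ may be any bounded smooth function, with bounded gradient, of finitely many statistics $\sum_jh(x_j)$ with $h\in C_c^\infty(\RR)$ even.

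Fix $L$ that is almost surely not one of the $x_j$, and take $\varphi$ supported in $(-L,L)$. Statistics whose test function is constant on the support of $\varphi$ are not moved. So we may condition on the number $m$ of points in $[0,L)$ and on all other points. We may then take $F$ to be a symmetric polynomial in $y_1,\dots,y_m$, where $y_j=x_j^2$.

Every permutation-equivariant polynomial vector field has the form $v_j=\sum_kF_k(y)y_j^k$, with $F_k$ symmetric. By density, the conditional expectation of
\[
\sum_{j\le m}\Big(\frac{\partial u_j}{\partial y_j}+\frac{2\nu u_j}{y_j}+\sum_{k>m}\frac{4u_j}{y_j-y_k}\Big)+4\sum_{j<k\le m}\frac{u_j-u_k}{y_j-y_k}
\]
vanishes for all fields $u_j=y_j\theta(y_j)v_j(y)$, with $v$ smooth and equivariant and $\theta\in C_c^\infty([0,L^2))$.

Let $h\in C_c^\infty(\RR)$ equal the identity near $0$. Take first $u_j=\delta h(y_j/\delta)$, and then $u_j=y_j\theta(y_j)\sum_{k\le m}\delta h((y_j-y_k)/\delta)$ with $\theta\ge0$. As $\delta\to0$, the displayed expression converges boundedly to a nonnegative limit. The limit is positive if there is a point at $0$ in the first case, and if two points coincide where $y\theta(y)>0$ in the second. So the points are almost surely positive and distinct.

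On the open chamber of distinct positive points, the identity determines the conditional density. Let $L$ range over a countable dense set. We find that, for every $m$, the law of $0<y_1<\dots<y_m$ given $(y_k)_{k>m}$ has density proportional to
\begin{equation}\label{DLR}
\mathbf 1_{y_m<y_{m+1}}\prod_{j\le m}y_j^{2\nu}\prod_{j<k\le m}(y_k-y_j)^4\prod_{j\le m<k}\Big(1-\frac{y_j}{y_k}\Big)^4 .
\end{equation}

\emph{Step 3: monotonicity.} On the ordered chamber, the mixed second derivatives of the logarithm of \eqref{DLR} in $y_1,\dots,y_m$ are positive. Increasing the exterior points multiplies \eqref{DLR} by an increasing function. By Holley's inequality for densities \cite{KR}, the law \eqref{DLR} is stochastically increasing in the exterior points. It is also covariant under dilations.

Take two independent solutions $(y_j)$ and $(\tilde y_j)$, and $\delta>0$. By Step 1, with probability tending to $1$ as $m\to\infty$, we have $y_k\le(1+\delta)\tilde y_k$ for all $k>m$. Hence every finite initial segment of $(y_j)$ is stochastically dominated by that of $((1+\delta)\tilde y_j)$. Let $\delta\to0$ and exchange the two solutions.
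\end{proof}

For the ensemble \eqref{DIII}, define $s$ by \eqref{form} with $a=0$. Ordinary integration by parts gives \eqref{stein}, with $1$ replaced by $1+(ws(w)+\nu)/(2n)$. The moment and tightness argument above therefore applies as $n\to\infty$. So \eqref{DIII} converges, and its limit $(x_j^\nu)$ is the law in Proposition~\ref{unique}.

\subsection{Proof of Theorems \ref{main} and \ref{bulk}}
Take a subsequential limit, under $\PP'$, of the pair of functions $s$ attached to $\varepsilon_1$ and $\varepsilon_2$. In \eqref{LE}, only the variables belonging to $\varepsilon_1$ are differentiated. So the first function remains a solution when its law is reweighted by any positive, bounded, smooth function of finitely many values of the second, with bounded gradient. By Proposition~\ref{unique}, or by \cite{BH} when $E>0$, the law of its poles is unchanged by this reweighting. Hence the two rescaled spectra converge to independent copies of the stated limit.

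The total variation distance between $\PP'$ and $\PP_g$ is at most $C\ell_0+o(1)$, and $\ell_0$ is arbitrary. So the same convergence holds under $\PP_g$. Let $\bar f(X)$ be the average in either theorem, and let $f_\infty$ be its claimed limit. The convergence of the pair gives $\EE_g\bar f\to f_\infty$ and $\EE_g\bar f^2\to f_\infty^2$. Therefore $\bar f\to f_\infty$ in probability. \qed

\end{document}
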